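\documentclass[11pt]{amsart}
\usepackage[hmargin=3cm,top=3cm,bottom=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[pdfborder={0 0 0}]{hyperref}

\newcommand\E{\mathbb E}
\newcommand\PP{\mathbb P}
\newcommand\R{\mathbb R}
\newcommand\T{\mathbb T}
\newcommand\eps{\varepsilon}
\newcommand\FF{\mathcal F}
\newcommand\cA{\mathcal A}
\newcommand\cJ{\mathcal J}
\newcommand\cL{\mathcal L}
\newcommand\cP{\mathcal P}
\newcommand\cE{\mathcal E}
\newcommand\sB{\mathsf B}
\newcommand\reg{\mathrm{reg}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand\step[1]{\smallskip\noindent{\it Step #1.}}
\newcommand\assump[2]{\smallskip\noindent{\bf Assumption (A#1)} (#2){\bf.}}

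\title[From Newton's equations to the Landau equation]{From Newton's equations to the Landau equation: the weak-coupling limit with frozen random shifts}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We derive the nonlinear, spatially inhomogeneous Landau equation with Coulomb kernel from a Hamiltonian system in the weak-coupling scaling: $N=\eps^{-3}$ particles interact through a potential of range $\eps$ and strength $\sqrt\eps$. The system is that of Kraichnan and of Mari and Kurchan, in which the potential of each pair is translated by a vector drawn once and for all. The size of these vectors tends to zero with $\eps$. The dynamics is deterministic and reversible, and no cut-off is imposed. The empirical measure converges at a polynomial rate for as long as the limit solution is regular. For spatially homogeneous data this covers every finite time interval, without smallness assumption.
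\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The Landau equation is expected to describe a dense gas whose particles interact weakly. In the \emph{weak-coupling limit} one places $N=\eps^{-3}$ particles in a unit box and lets them follow Newton's equations with pair potential $\sqrt\eps\,\phi(x/\eps)$. In a unit of time each particle suffers about $\eps^{-1}$ deflections of size $\sqrt\eps$, and these should add up to a diffusion in velocity \cite{Spohn,BPS}. Proving this is a long-standing problem, even for short times. Collisions are not isolated, their number diverges, and perturbation theory around free motion breaks down after a time $\eps^{2/3}$.

Carrapatoso \cite{Car} recalls this problem and treats its stochastic counterpart in the spirit of Kac: Newton's equations are replaced by the Markov process of Balescu and Prigogine, for which he proves propagation of chaos in the case of Maxwellian molecules. In that approach the Landau coefficients and the irreversibility are already present in the particle system.

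Here we keep Newton's equations and the exact weak-coupling scaling. We study the Hamiltonian
\begin{equation}\label{ham}
\mathcal H_N=\sum_{i=1}^N\frac{|v_i|^2}2+\sqrt\eps\sum_{i<j}\phi\Big(\frac{x_i-x_j-\theta_{ij}}\eps\Big),\qquad N\eps^3=1,
\end{equation}
on $(\T^3\times\R^3)^N$. The \emph{shifts} $\theta_{ij}$ are independent vectors of size $\ell$ which do not depend on time. This family of systems was introduced by Mari and Kurchan \cite{MK}, following Kraichnan \cite{Kr}, to interpolate between the ordinary gas ($\ell=0$) and a mean-field gas (uniform shifts). For every value of the shifts the flow is reversible and conserves energy, momentum and phase-space volume. We prove that it converges to the Landau equation when $\eps$ and $\ell$ tend to zero together.

\subsection{Known results}
For Newton's equations in the weak-coupling scaling, Bobylev, Pulvirenti and Saffirio \cite{BPS} proved consistency with the Landau equation at first order in time. Vel\'azquez and Winter \cite{VW,Win} obtained the limit from a truncated BBGKY hierarchy. Linear Landau equations have been derived for one particle in a random field \cite{KP,DGL}, for a tagged particle in a free gas \cite{BLB}, and near equilibrium at low density \cite{Cat,LB}. For the related Lenard--Balescu equation see \cite{DSR,DLB}. Nonlinear collisional equations have been derived from mechanics in the Boltzmann--Grad regime \cite{Lan,DHM,OAI}. Those proofs rely on collisions being rare.

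Kac's programme for the homogeneous Landau equation has advanced much further. After \cite{Car}, hard potentials were treated in \cite{FG} and the Coulomb case in \cite{FW1,Tab}. Feng and Wang \cite{FW2} have recently obtained a rate in the Coulomb case, uniformly in time. All these results start from a stochastic dynamics.

We know of no published derivation of the nonlinear Landau equation, on a time interval of positive length, from a Hamiltonian system at the density $N\eps^3=1$.

\subsection{Main results}
Let $\phi\not\equiv0$ be smooth, radial and supported in $\{|q|\le1/2\}$. No sign is imposed on it. With $\hat\phi(|\xi|)=\int\phi(q)e^{-\mathrm i\xi\cdot q}dq$, set
\begin{equation}\label{ab}
a(u)=\frac{\Lambda}{|u|}\Big(I-\frac{u\otimes u}{|u|^2}\Big),\quad b=\nabla\cdot a=-\frac{2\Lambda u}{|u|^3},\quad \Lambda=\frac1{8\pi}\int_0^\infty r^3\hat\phi(r)^2dr .
\end{equation}
The Landau equation is
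\begin{equation}\label{landau}
\partial_tf+v\cdot\nabla_xf=Q(f,f):=\nabla_v\cdot(A_f\nabla_vf-b_ff),\qquad A_f=a*_vf,\quad b_f=b*_vf .
\end{equation}
We call a solution on $[0,T]\times\T^3\times\R^3$ \emph{regular} if it is a smooth probability density, if it decays with all its derivatives faster than any power of $|v|$, uniformly in $(t,x)$, and if $\inf_{t,x}\int f\,dv>0$.

\subsubsection*{Initial data}
Let $k\in C_c^\infty(\R^3)$ be an even probability density and let $k_\ell$ be the periodisation of $\ell^{-3}k(\cdot/\ell)$. The initial states $z_i(0)=(x_i(0),v_i(0))$ have law $f_0$, the shifts $\theta_{ij}=-\theta_{ji}$, $i<j$, have law $k_\ell$, and all these variables are independent. There is no other randomness. We write $z_i(t)$ for the flow of \eqref{ham} and $\mu_t=N^{-1}\sum_i\delta_{z_i(t)}$.

\begin{thm}\label{main}
There is an absolute constant $\alpha_0>0$ with the following property. Let $0<\alpha\le\alpha_0$ and let $f$ be a regular solution of \eqref{landau} on $[0,T]$. Assume either that $\ell=\eps^\alpha$, or that $f$ does not depend on $x$ and $\eps^\alpha\le\ell\le1$.
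\begin{enumerate}[(1)]
\item There is a constant $C$ such that, for every $p\ge1$ and all $N$,
\[
\PP\Big(\sup_{0\le t\le T}W_1(\mu_t,f_t)>C\eps^{2\alpha}\Big)\le C_pN^{-p}.
\]
In particular, for every fixed value of the shifts outside a set of probability $C_{2p}N^{-p}$, the initial states for which this bound fails have probability at most $N^{-p}$.
\item For every $n$, the paths $z_1,\dots,z_n$ converge in law, in the uniform topology, to $n$ independent solutions of
\begin{equation}\label{sde}
dX=V\,dt,\qquad dV=2b_f(t,X,V)\,dt+\sqrt{2A_f(t,X,V)}\,dB
\end{equation}
with initial law $f_0$. Their law at time $t$ is $f_t$.
\end{enumerate}
\end{thm}

Regular solutions exist locally in time for large smooth data with Gaussian decay and no vacuum \cite{HST}, and globally for smooth data close to a Maxwellian \cite{Guo,CDH}. In the homogeneous case, Guillen and Silvestre \cite[Theorem 1.2]{GS} proved that any datum bounded by a Maxwellian has a global solution, which lies in the Schwartz class at positive times. Combined with \cite{HST}, this makes Theorem~\ref{main} valid for every $T$ whenever $f_0=f_0(v)$ and, for some $c>0$, $e^{c|v|^2}f_0$ belongs to all the spaces $H^n$.

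\begin{rem}
The theorem does not cover $\ell=0$, which remains open. The exponent $\alpha_0$ is small, so the shifts vanish on the macroscopic scale but are large compared with $\eps$. They make the impact parameter of a \emph{first} encounter almost uniform. Simultaneous interactions, recollisions, slow encounters with large deflections and bound clusters all remain in the system and have to be controlled.
\end{rem}

\subsection{Strategy}
As in \cite{MM,Car}, we separate consistency from stability. There is no Markov generator here, and we proceed in four stages.

First, we look at a shift only when the two particles meet, and compute the mean force conditionally on the recent past. To do so we compare the system with the one in which a single interaction is deleted. The leading term integrates to zero exactly, and the next one is the Landau operator. This is a dynamical form of the cavity method \cite{MPV}. Exploring a frozen environment along the trajectory is classical for one particle, see \cite{KP,LT}.

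Second, we show that any finite group of particles is dominated by independent diffusions, down to a velocity scale close to $\eps^{1/4}$. It follows that the encounters left out of the first stage form clusters of bounded size.

Third, the motion inside such a cluster is not perturbative, but the rest of the gas heats it until it breaks up. The study of the dispersions of sub-clusters is reminiscent of \cite{FT}.

Fourth, we prove a stability estimate for \eqref{landau} in a negative Sobolev norm. The four stages depend on each other and are closed by a stopping time.

\subsection{Organisation of the paper}
Section~\ref{s2} collects facts on the two models. In Section~\ref{s3} we state four assumptions and prove the consistency estimates which follow from them. In Section~\ref{s4} we show that the particle system satisfies these assumptions, and obtain Theorem~\ref{main}(1). Section~\ref{s5} deals with trajectories.

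\section{The Landau model and the particle system}\label{s2}

\subsection{Limit equation}
For a regular solution, $A_f$ and $b_f$ are bounded with all their derivatives, and
\begin{equation}\label{ell}
A_f(t,x,v)\ge C^{-1}\langle v\rangle^{-3}I .
\end{equation}
Indeed $\xi\cdot a(v-v_*)\xi=\Lambda\dist(v_*,v+\R\xi)^2|v-v_*|^{-3}$ for $|\xi|=1$, and $f(t,x,\cdot)$ puts a fixed mass in a fixed ball at a fixed distance from any line.

For $u\ne0$ and $n=0,1$ let $g_n(q)=-\int_0^\infty\sigma^n\nabla\phi(q-\sigma u)\,d\sigma$. Then
\begin{equation}\label{GK}
-\int\nabla\phi\otimes g_0\,dq=a(u),\qquad-\int\nabla^2\phi\;g_1\,dq=b(u).
\end{equation}
By Plancherel's formula the first integral equals $(8\pi^2|u|)^{-1}\int_{u^\perp}\xi\otimes\xi\,\hat\phi^2\,d\xi$, which is $a(u)$. The second identity follows by taking the divergence in $u$ and integrating by parts in $q$.

\subsection{Particle system}
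Put $\delta=\sqrt\eps$, so that $N=\delta^{-6}$, and
\[
x_{ij}=x_i-x_j,\quad u_{ij}=v_i-v_j,\quad q_{ij}=\frac{x_{ij}-\theta_{ij}}\eps,\quad F_{ij}=-\frac1\delta\nabla\phi(q_{ij}).
\]
Differences on the torus are represented by vectors of minimal length. Newton's equations read $\dot x_i=v_i$, $\dot v_i=\sum_jF_{ij}$. The \emph{first contact} of a pair $e=ij$ occurs at $\tau_e=\inf\{t\ge0:|q_e(t)|\le1\}$, and $e$ is \emph{revealed} at time $t$ if $\tau_e\le t$. Let $\FF_t$ be generated by the initial states, the set of pairs revealed at time $t$, and their shifts. We write $\E_t$ and $\PP_t$ for conditioning on $\FF_t$.

\begin{lemma}\label{reveal}
The motion on $[0,t]$ is $\FF_t$-measurable. Given $\FF_t$, the unrevealed shifts are independent, and $\theta_e$ has the law $k_\ell$ conditioned to avoid the closed $\eps$-neighbourhood of the curve $x_e([0,t])$.
\end{lemma}

\begin{proof}
Fix a set $E$ of pairs and consider the motion in which only these pairs interact. It depends only on the initial states and on $(\theta_e)_{e\in E}$. By uniqueness for Newton's equations, $E$ is the revealed set if and only if, along this auxiliary motion, $\dist(\theta_e,x_e([0,t]))\le\eps$ exactly for $e\in E$. In that case the two motions coincide on $[0,t]$. The condition on the shifts outside $E$ is a product condition.
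\end{proof}

\subsection{Scales and conventions}
Let $\beta=\alpha/50$, so that $\ell\ge\delta^{100\beta}$, and set
\begin{equation}\label{scales}
h=\delta^{1.51},\quad w=\delta^{0.48},\quad H=w^2,\quad\Theta=\delta^{0.1},\quad\eta=\delta^{0.05},\quad D=\delta^{-0.005}.
\end{equation}
Particles move almost freely during a time $h$. An encounter with relative speed at least $w$ is much shorter than $h$ and has a small deflection angle. Multiples of $h$ are called \emph{grid times} and multiples of $H$ \emph{coarse times}. We change $h$ by a factor close to one to make $T$ a grid time, and round the other durations to multiples of $h$.

We always take $\delta$ small. The notation $X\lesssim Y$ means $|X|\le C\delta^{-C_0\beta}Y$ with $C_0$ absolute. We choose $\alpha_0$ so small that $C_0\beta<10^{-3}$ for each of the finitely many such constants below.

Events are \emph{negligible} if their probability is $O(\delta^p)$ for all $p$, uniformly in particle labels and times. Their complements hold \emph{with overwhelming probability} (w.o.p.). As in \cite{EY}, $X\prec Y$ means that for every $c>0$ we have $|X|\le\delta^{-c}Y$ w.o.p. These notions are stable under polynomially many unions, and the conditional probability of a negligible event is $\prec\delta^p$ for all $p$. Forces are always bounded by $CN/\delta$, so bounds at fixed times extend to all times through a polynomial net. Finally, $\chi$ is a smooth radial cut-off, equal to $1$ on the unit ball and to $0$ outside the ball of radius $2$.

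\section{Consistency estimates for the particle system}\label{s3}

\subsection{Framework}
For a grid time $s$ we denote the free extrapolation of $q_e$ by
\[
q^s_e(t)=\eps^{-1}\big(x_e(s)+(t-s)u_e(s)-\theta_e\big).
\]

\begin{definition}\label{defreg}
A pair $e$ is \emph{regular} at the grid time $s$ if it is unrevealed at $s$, if $|u_e(s)|\ge w$, and if the segment $x_e(s)+[h,3h]u_e(s)$ is at distance more than $5\eps$ from $x_e([0,s])$. Otherwise it is \emph{irregular}.
\end{definition}

This property is $\FF_s$-measurable. For $t\in[s+h,s+2h)$ we put $t^-=s$, and we let $F_i^\reg(t)$ be the sum of the $F_{ij}(t)$ over the pairs regular at $t^-$. On $[0,h)$ we put $F_i^\reg=0$. All other pair forces are called irregular. Define
\[
R_i(t)=\int_0^tF_i^\reg,\qquad\tilde v_i=v_i(0)+R_i,\qquad\tilde x_i(t)=x_i(0)+\int_0^t\tilde v_i,\qquad P_i=v_i-\tilde v_i .
\]
Thus $P_i$ is the impulse of the irregular forces. With $k_{ij}=k_\ell(x_{ij}(s))$ and $\sum'_j$ the sum over the pairs $ij$ regular at $s$, set
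\[
A_i(s)=\frac1N{\sum_j}'k_{ij}\,a(u_{ij}(s)),\qquad b_i(s)=\frac1N{\sum_j}'k_{ij}\,b(u_{ij}(s)).
\]
We consider the following $\FF_s$-measurable conditions, each required for every $i$.

\assump1{Non-concentration}
Every ball of radius $\lambda\ge w$ contains at most $\delta^{-\beta}N\lambda^3$ of the velocities $v_j(s)$. At most $\delta^{-\beta}Nw^3$ pairs $ij$ are irregular at $s$.

\assump2{Revealed neighbours}
For each $t\in[s,s+2h]$, at most $D$ pairs $ij$ revealed at $s$ satisfy $|q_{ij}^s(t)|\le1$.

\assump3{Velocities and irregular impulses}
For $t,t'\le s$ with $|t-t'|\le\Theta$, we have $|v_i(t)|\le\delta^{-\beta}$ and $|P_i(t)-P_i(t')|\le w$.

\assump4{Coefficients}
With a sum over grid times,
\[
|A_i(s)-A_f(s,z_i(s))|\le\delta^{4\beta},\qquad h\sum_{s'\le s}|b_i(s')-b_f(s',z_i(s'))|^2\le\delta^{8\beta}.
\]

Let $\tau$ be the first grid time at which one of these conditions fails, or $T$ if there is none in $[0,T]$. In this section we estimate the motion up to $\tau$. For $s<\tau$, dyadic summation and (A4) give
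\begin{equation}\label{sums}
\frac1N{\sum_j}'\big(1+|u_{ij}|^{-3}\big)\lesssim1,\qquad|b_i|\lesssim1,\qquad\frac1N{\sum_j}'\frac{k_{ij}}{|u_{ij}|}=\frac{\tr A_i}{2\Lambda}\le C .
\end{equation}
Moreover the set excluded in Lemma~\ref{reveal} has $k_\ell$-measure $\lesssim\eps^2$. Outside this set an unrevealed shift therefore has conditional density $(1+O(\delta^3))k_\ell$.

\subsection{Consistency theorem}
Fix $s<\tau$. Let $\Omega_s$ be the event that, for all $i$ and $t\in[s,s+3h]$, at most $D/2$ pairs $ij$ unrevealed at $s$ satisfy $|q_{ij}^s(t)|\le2$. For a pair $e$ unrevealed at $s$, define $\Omega_s^e\supset\Omega_s$ in the same way but without counting $e$. The \emph{cavity motion}, marked by $^\circ$, starts from the true state at time $s$ and has the interaction $e$ deleted. We split its forces with the same lists of regular pairs. Given $\FF_s$, neither this motion nor $\Omega_s^e$ depends on $\theta_e$.

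\begin{lemma}\label{short}
We have $\PP_s(\Omega_s^c)\le C_p\delta^p$ for all $p$. On $\Omega_s^e$, for any value of $\theta_e$, both motions satisfy on $[s,s+2h]$
\begin{equation}\label{crude}
\sum_j|F_{ij}|\le\frac{CD}\delta,\qquad\int_s^{s+2h}\sum_j|F_{ij}|\le\delta^{1/2},\qquad|q_{ij}-q_{ij}^s|\le\delta^{0.01}.
\end{equation}
If moreover $F_e=0$ on $[s,t_0]$ and $\int_s^t|F_e|\le\iota$, where $t_0\le t\le s+2h$, then at time $t$
\begin{equation}\label{cav}
\sum_l|x_l-x_l^\circ|\le C\iota\,(t-t_0),\qquad\sum_{e'\ne e}|F_{e'}-F_{e'}^\circ|\le CD\delta^{-3}\iota\,(t-t_0).
\end{equation}
\end{lemma}

\begin{proof}
For fixed $i$ and $t$, the number of unrevealed pairs with $|q_{ij}^s(t)|\le3$ is a sum of independent Bernoulli variables with total mean at most $C\ell^{-3}\ll D$. Chernoff's bound and a net of times give the first claim.

As long as $|q_{ij}-q_{ij}^s|\le1/2$ for all pairs, only pairs with $|q_{ij}^s|\le1$ interact. By (A2) there are at most $2D$ of them for each particle. Since $Dh/\delta=\delta^{0.505}$ and $Dh^2\delta^{-3}=\delta^{0.015}$, a continuity argument gives \eqref{crude}.

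The same count bounds the second sum in \eqref{cav} by $CD\delta^{-3}$ times the first. Hence $M=\sup_{[s,t]}\sum_l|v_l-v_l^\circ|$ satisfies $M\le2\iota+CDh^2\delta^{-3}M$. So $M\le3\iota$, and \eqref{cav} follows.
\end{proof}

\begin{thm}[Consistency]\label{cons}
Let $J$ be a set of $n$ particles, $i\in J$, and $Y=(v_l,\tilde v_l,\tilde x_l/\delta)_{l\in J}$, with positions lifted to $\R^3$. Write $\nabla_l=\nabla_{v_l}+\nabla_{\tilde v_l}$. Let $h\le s<\tau$ and $t^-=s$. For every $\FF_s$-measurable function $\Phi\in C_b^2(\R^{9n};\R^3)$,
\begin{multline}\label{mean}
\Big|\E_s\big[F_i^\reg(t)\cdot\Phi(Y(t))\big]-\big(2b_i(s)\cdot\Phi+A_i(s):\nabla_i\Phi\big)(Y(s))\Big|\\
\le\delta^{0.45}\big(\|\Phi\|_\infty+\|\nabla\Phi\|_\infty\big)+C_n\delta^{1/2}\|\nabla^2\Phi\|_\infty .
\end{multline}
Moreover
\begin{equation}\label{var}
\E_s|R_i(t)-R_i(s+h)|^2\le Ch .
\end{equation}
\end{thm}

\begin{proof}
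\step1 Fix a pair $e=ij$ regular at $s$. Put $u=u_e(s)$ and $\kappa=\delta^{1/2}/|u|\le\delta^{0.02}$. We condition on all the other shifts and assume $\Omega_s^e$; its complement contributes $O(\delta^p)\|\Phi\|_\infty$. In place of $\theta_e$ we use the variable
\[
q=\eps^{-1}(x_e^\circ(t)-\theta_e).
\]
By \eqref{crude}, $F_e(t)=0$ unless $|q|\le1$. When $|q|\le1$, the shift lies within $2\eps$ of the segment of Definition~\ref{defreg}, hence outside the excluded set. So on the unit ball $q$ has density $N^{-1}(k_{ij}+O(\delta^{3/2}))$.

For $|q|\le1$ the pair does not interact before $t_0=t-4\eps/|u|$, and $t_0>s$. Apply \eqref{cav} with $\iota=C\delta/|u|$. Its two sums are at most $C\eps\kappa^2$ and $CD\kappa^2/\delta\le C\kappa/\delta$. Since velocities vary by at most $\delta^{1/2}$, we have $q_e(t-\eps\sigma)=q-\sigma u+O(\kappa)$ for $0\le\sigma\le4/|u|$. Integrating the forces once and twice gives, at time $t$,
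\[
v_i-v_i^\circ=\delta g_0(q)+O\Big(\frac{\kappa\delta}{|u|}\Big),\quad v_j-v_j^\circ=-\delta g_0(q)+O\Big(\frac{\kappa\delta}{|u|}\Big),\quad q_e=q+2\delta g_1(q)+O\Big(\frac{\kappa\delta}{|u|^2}\Big).
\]
Here $|g_0|\le C/|u|$ and $|g_1|\le C/|u|^2$. If $e$ is also regular at $s-h$, the first two expansions hold for $\tilde v_i$ and $\tilde v_j$ as well. All remaining coordinates of $Y-Y^\circ$ are $O(\kappa\delta/|u|)$. Therefore, with $\nabla_j=0$ if $j\notin J$,
\begin{align*}
F_{ij}(t)&=-\delta^{-1}\nabla\phi(q)-2\nabla^2\phi(q)g_1(q)+O(\kappa|u|^{-2}),\\
\Phi(Y)&=\Phi(Y^\circ)+\delta\,g_0\cdot(\nabla_i-\nabla_j)\Phi(Y^\circ)+O\big(\kappa\delta|u|^{-1}\|\nabla\Phi\|_\infty+\delta^2|u|^{-2}\|\nabla^2\Phi\|_\infty\big).
\end{align*}

\step2 We multiply these expansions and integrate in $q$. The term of order $\delta^{-1}$ vanishes, because $Y^\circ$ does not depend on $q$ and $\int\nabla\phi=0$. By \eqref{GK}, the mean of $F_{ij}(t)\cdot\Phi(Y(t))$ over $\theta_e$ is
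\begin{equation}\label{pair}
\frac{k_{ij}}N\Big(2b(u)\cdot\Phi+a(u):(\nabla_i-\nabla_j)\Phi\Big)(Y^\circ(t)),
\end{equation}
with an error at most
\[
\frac{Ck_{ij}}N\Big(\frac{\delta^{1/2}}{|u|^3}\|\Phi\|_\infty+\frac{\delta^{1/2}}{|u|^2}\|\nabla\Phi\|_\infty+\frac\delta{|u|^2}\|\nabla^2\Phi\|_\infty\Big)+\frac{C\delta^{1/2}}N\|\Phi\|_\infty .
\]
If $e$ is irregular at $s-h$ we only use $|Y-Y^\circ|\le C\delta/|u|$. This adds an error $Ck_{ij}\|\nabla\Phi\|_\infty/(Nw)$, and by (A1) these errors add up to $\lesssim w^2\|\nabla\Phi\|_\infty$. At most $n$ terms contain $\nabla_j$, and each is $\lesssim\|\nabla\Phi\|_\infty/(Nw)$. Finally $|Y^\circ(t)-Y(s)|\le C_n\delta^{1/2}$. Summing over $j$ with \eqref{sums} proves \eqref{mean}.

\step3 Let $X=R_i(t)-R_i(s+h)$, so that $|X|^2=\sum'_j\int_{s+h}^tF_{ij}(t')\cdot X\,dt'$. Define $q$ as above at time $t'$. For $|q|\le1$ the pair interacts only within $4\eps/|u|$ of $t'$, so \eqref{cav} gives $|X-X^\circ|\le C\delta/|u|$. By the last bound in \eqref{sums}, the terms $F_{ij}\cdot(X-X^\circ)$ contribute at most $Ch$. By Step 2 the mean of $F_{ij}(t')$ over $\theta_e$ is $\lesssim N^{-1}|u|^{-2}$. Since $|X^\circ|\le\delta^{1/2}$, the terms $F_{ij}\cdot X^\circ$ contribute $\lesssim\delta^{1/2}h$.
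\end{proof}

\begin{rem}
Take $k_\ell\equiv1$ and $\Phi=\nabla_i\Psi$, and sum \eqref{pair} over $i$ and $j$. The result is the generator of the master equation of \cite{Car}, with the Coulomb kernel, applied to $\Psi$.
\end{rem}

\subsection{Impulse and work of the regular forces}
For a set $G$ of particles, $v_G$ denotes their mean velocity.

\begin{lemma}\label{incr}
\begin{enumerate}[(i)]
\item For all $p$, $\|R_i(t\wedge\tau)-R_i(t'\wedge\tau)\|_{L^p}\le C_p(|t-t'|+\delta)^{1/2}$.
\item Fix $K$ and $c\in(0,10^{-3})$, and let $\delta^{0.495}\le V\le w$. The following holds w.o.p. If $2\le|G|\le K$ and the velocities of $G$ have diameter at most $V$ throughout an interval $I\subset[0,\tau]$ of length $\sigma$, then
\[
\delta^c\sigma-\delta^{-c}V\sqrt{\sigma+\delta}\le\int_I\sum_{i\in G}(v_i-v_G)\cdot F_i^\reg\,dt\le C_K\sigma+\delta^{-c}V\sqrt{\sigma+\delta}.
\]
\end{enumerate}
\end{lemma}

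\begin{proof}
(i) For $h\le s<\tau$ let $X_s=R_i(s+2h)-R_i(s+h)$. Put $X_s=0$ if $s\ge\tau$, and also on the negligible event that this increment exceeds $\delta^{1/2}$. Along even and along odd grid times, the variables $X_s-\E_sX_s$ are martingale differences. They are bounded by $2\delta^{1/2}$ and have conditional variance at most $Ch$. By the Burkholder--Rosenthal inequality \cite{Pin}, their sum over a duration $\sigma$ has $L^p$ norm at most $C_p(\sigma+\delta)^{1/2}$. By \eqref{mean} and (A4), the means $\E_sX_s$ add up to at most $C\sqrt\sigma$. The boundedly many steps at the two ends cost $C\delta^{1/2}$ by \eqref{crude}.

(ii) Let $\Phi_i=(v_i-v_G)\chi((v_i-v_G)/2V)$, so that $\|\nabla^n\Phi_i\|_\infty\le CV^{1-n}$. We repeat the argument with $X_s=\int_{s+h}^{s+2h}\sum_{i\in G}\Phi_i\cdot F_i^\reg$. On $\Omega_s$ we have $|X_s|\le CV\delta^{1/2}$ and $|\frac d{dt}\Phi_i|\le CD/\delta\le V/h$. An integration by parts and \eqref{var} give $\E_sX_s^2\le CV^2h$. So the martingale part and the end steps are $\prec V\sqrt{\sigma+\delta}$. For $s\in I$, \eqref{mean} gives
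\[
h^{-1}\E_sX_s=(1-|G|^{-1})\sum_{i\in G}\tr A_i(s)+O(\delta^{0.005}).
\]
By (i) and (A3), $|v_i|\prec1$ on $[0,\tau]$. Hence (A4) and \eqref{ell} place this quantity between $\delta^c$ and $C_K$, w.o.p.
\end{proof}

Together with (A3) and \eqref{crude}, the lemma shows that on $[0,\tau]$, w.o.p.,
\begin{equation}\label{hold}
\begin{gathered}
|P_i(t)-P_i(t')|\le2w(1+|t-t'|/\Theta),\qquad|z_i-\tilde z_i|\le\delta^{0.37},\\
|v_i|\prec1,\qquad|v_i(t)-v_i(t')|\prec|t-t'|^{1/2}+w ,
\end{gathered}
\end{equation}
where $\tilde z_i=(\tilde x_i,\tilde v_i)$.

\subsection{Comparison with independent particles}
Write $S_\sigma(x,v)=(x+\sigma v,v)$ and $\Box_\lambda(x,v)=\{(x',v'):|x'-x|\le\lambda^3,\ |v'-v|\le\lambda\}$. For small $\lambda$ this box has volume $C\lambda^{12}$.

\begin{lemma}\label{box}
Let $J$ be a set of $n$ particles, $\delta^{1/2}\le\omega\le w$, and $s<t$ grid times. Let $\cP$ be the event that $t\le\tau$ and
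\[
|P_j(t')-P_j(t'')|\le2\omega(1+|t'-t''|/\Theta)\qquad(j\in J,\ t',t''\in[s,t]).
\]
Then, uniformly in the points $\zeta_j$,
\[
\PP_s\big(\cP;\ z_j(t)\in\Box_\omega(\zeta_j)\text{ for all }j\in J\big)\prec\big(\omega^2/(t-s)\big)^{6n}.
\]
\end{lemma}

\begin{proof}
Fix a small $c>0$. On $\cP$, the velocities of $J$ vary by $\prec\sqrt\sigma$ during any time $\sigma\ge\omega^2$.

\step1 Suppose that $\sigma=t-s$ lies in $[\delta^{-c}\omega^2/2,\delta^c]$. Put $c_0=\min(c/3,\beta)$ and $c_1=c_0/(12n+9)$. We show that
\begin{equation}\label{onestep}
\PP_s\big(\cP;\ z_j(t)\in\Box_{\lambda\sqrt\sigma}(\zeta_j)\text{ for all }j\big)\prec\lambda^{12n}\qquad(\delta^{c_1}\le\lambda\le1).
\end{equation}
We may assume $s<\tau$. Let $\bar A_j=A_f(s,z_j(s))$. Let $R'_j$ equal $R_j-R_j(s)$ until time $\tau+h$, and continue it afterwards by independent Brownian motions with covariance $2\bar A_j$ per unit time. Consider
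\[
X=\Big(\sigma^{-3/2}\int_s^tR'_j,\ \sigma^{-1/2}R'_j(t)\Big)_{j\in J}.
\]
For $\xi=(\xi_j^x,\xi_j^v)_j$ set $p_j(t')=\sigma^{-1/2}\xi_j^v+\sigma^{-3/2}(t-t')\xi_j^x$ and
\[
M(t')=\exp\sum_j\Big(\mathrm i\int_s^{t'}p_j\cdot dR_j-\int_{t'}^tp_j\cdot\bar A_jp_j\Big).
\]
Then $\E_se^{\mathrm i\xi\cdot X}=\E_sM(t\wedge(\tau+h))$ and $\dot M=\sum_j(\mathrm ip_j\cdot F_j^\reg+p_j\cdot\bar A_jp_j)M$.

Now $M(t')$ is an $\FF_s$-measurable function of $Y(t')$, with $\nabla_jM=\mathrm ip_jM$. Since $\sigma\ge\delta$, its derivatives of order $l$ are at most $C(|\xi|/\sqrt\sigma)^l$. The event $\{t'<\tau+h\}$ equals $\{t'^-<\tau\}$, so we can apply \eqref{mean} for $t'\ge s+2h$. For the first two steps we use \eqref{crude}. By (A4) and \eqref{hold},
\[
|A_j(t'^-)-\bar A_j|\prec\delta^{4\beta}+\sqrt\sigma+w,\qquad\int|b_j(t'^-)|\,dt'\le C\sigma+\delta^{4\beta}\sqrt\sigma .
\]
The remaining errors are at most $C(1+|\xi|)^3(\delta^{0.45}+\sqrt{\delta/\sigma})$. Thus
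\[
|\E_se^{\mathrm i\xi\cdot X}-M(s)|\prec\delta^{c_0}(1+|\xi|)^3 .
\]

Esseen's inequality \cite{Ess} bounds the probability of any rectangle with half-sides $\lambda_l$ by $C\prod\lambda_l$ times the integral of the modulus of the characteristic function over $\{|\xi_l|\le1/\lambda_l\}$. Here $\int M(s)\,d\xi=C\prod_j\det\bar A_j^{-1}\prec1$. So $X$ lies in a given product of boxes $\Box_{2\lambda}$ with conditional probability $\prec\lambda^{12n}(1+\delta^{c_0}\lambda^{-12n-9})\le2\lambda^{12n}$.

On $\cP$, the increments $z_j(t)-S_\sigma z_j(s)$, rescaled in the same way, differ from $X$ by at most $C\delta^{c/2}\ll\lambda^3$. Their spatial parts are $\prec\sigma^{3/2}$ before rescaling, so the torus plays no role. This proves \eqref{onestep}.

\step2 In the general case let $\sigma_0=\min(t-s,\delta^c)$ and $\sigma_l=\delta^{lc_1}\sigma_0$. Let $l_*$ be the first index with $\sigma_{l_*}<\delta^{-c}\omega^2$; it is bounded independently of $\delta$. For $1\le l\le l_*$ we have $\sigma_l\ge\omega^2$. For any $c'>0$, the event in the lemma therefore implies w.o.p.
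\[
z_j(t-\sigma_l)\in\Box_{\delta^{-c'}\sqrt{\sigma_l}}(S_{-\sigma_l}\zeta_j)\qquad(j\in J,\ 1\le l\le l_*).
\]
Apply \eqref{onestep} successively on the intervals $[t-\sigma_{l-1},t-\sigma_l]$. As $c'$ is arbitrary, the probability is $\prec(\sigma_{l_*}/\sigma_0)^{6n}\le C(\delta^{-2c}\omega^2/(t-s))^{6n}$. As $c$ is arbitrary, the lemma follows.
\end{proof}

We shall use the lemma in the following form. Add to each $z_j(t)$ an independent variable, uniform on $\Box_\omega(0)$, and suppose $\sigma=t-s\ge\omega^2$. On $\cP$, outside a negligible event, these \emph{blurred} states have a joint conditional density
\begin{equation}\label{dens}
\prec\sigma^{-6n},\quad\text{carried by }\prod_j\Box_{\delta^{-c}\sqrt\sigma}(S_\sigma z_j(s))\text{ for any fixed }c>0.
\end{equation}

Let $Z_j(s)$ be the state blurred at scale $w$ at the coarse time $s>0$, and let $Z_j(0)=z_j(0)$. For $c>0$, let $\PP^*$ be the law under which the $Z_j$ are independent solutions of $dX=Vdt$, $dV=\delta^{-c}dB$ with initial law $f_0$.

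\begin{prop}\label{dom}
Fix $n$ and $c>0$. Let $J$ be a set of at most $n$ particles, $\mathcal S$ a set of at most $n$ coarse times, and $\mathcal B$ an event defined by $(Z_j(s))_{j\in J,s\in\mathcal S}$. Let $E$ be a set of pairs in $J$, with given $s_e\in\mathcal S$ and $U_e\ge w$. Let $\mathcal C$ be the event that $\max\mathcal S\le\tau$ and that, for every $e\in E$,
\[
\tau_e\in[s_e,s_e+2H],\qquad\tau_e\le\tau,\qquad|u_e(\tau_e)|\le U_e .
\]
Then, for all $p$,
\[
\PP(\mathcal B\cap\mathcal C)\le\delta^{-C_nc}\,\PP^*(\mathcal B)\prod_{e\in E}\big(\ell^{-3}\eps^2HU_e\big)+O(\delta^p).
\]
\end{prop}

\begin{proof}
Specify for each $e$ the step $(s',s'+h]$ containing $\tau_e$, or that $\tau_e=0$. There are at most $CH/h$ choices. On $\Omega_{s'}$, such a contact requires $\theta_e$ to lie within $2\eps$ of an $\FF_{s'}$-measurable segment of length at most $2hU_e$. Since $hU_e\ge\eps$, the conditional probability of this is at most
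\begin{equation}\label{contact}
C\ell^{-3}\eps^2hU_e .
\end{equation}
By Lemma~\ref{reveal}, these bounds multiply for contacts in the same step. They also hold for contacts at time $0$, given the initial states.

Add to $\mathcal S$ the time $0$ and those endpoints of the coarse intervals containing the chosen steps which do not exceed $\max\mathcal S$. Let $s<t$ be consecutive times of the enlarged set and $\sigma=t-s$. By \eqref{hold}, $\cP$ holds w.o.p. with $\omega=w$ when $t\le\tau$, and $Z_j(t)\in\Box_{\delta^{-c/3}\sqrt\sigma}(S_\sigma Z_j(s))$. On this box the transition density of $\PP^*$ is at least $C^{-1}\delta^{6c}\sigma^{-6}$.

If $(s,t]$ contains no chosen step, \eqref{dens} bounds the conditional law of $Z(t)$ by $\delta^{-C_nc}$ times the transition kernel of $\PP^*$. Otherwise $\sigma=H$, and the blurring alone has density $C\sigma^{-6}$ for each particle. In that case we get the same bound, multiplied by the factors \eqref{contact} of the contacts in $(s,t]$. Contacts after $\max\mathcal S$ contribute their factors \eqref{contact} only. We conclude by conditioning successively and summing over the choices.
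\end{proof}

\section{Application to the Landau equation}\label{s4}

\begin{thm}\label{close}
With overwhelming probability, Assumptions (A1)--(A4) hold at time $\tau$, and $\sup_{t\le\tau}W_1(\mu_t,f_t)\le C\eps^{2\alpha}$.
\end{thm}

If the assumptions hold at time $\tau$, then $\tau=T$ by definition. So this theorem implies Theorem~\ref{main}(1); the statement for fixed shifts follows from Markov's inequality.

\subsection{Proof of assumption (A1)}
Fix a small $c>0$. For coarse times $s\le t$ put $\sigma=t-s+H$, and write $(X,U)=Z_i-Z_j$. Define the \emph{loop} $\cL_{ij}(s,t)$ as the event
\[
|U(s)|+|U(t)|\le\delta^{-c}\sqrt\sigma,\qquad\dist\big(X(s)+[0,H]U(s),\,X(t)+[0,H]U(t)\big)\le\delta^{-c}w^3 .
\]

\begin{lemma}\label{loop}
We have $\PP^*(\cL_{ij}(s,t)\mid Z_i)\le\delta^{-Cc}w^7\sigma^{-2}$. Moreover the following holds w.o.p. for every grid time $s_0\le\tau$ in $[t,t+H)$.
\begin{enumerate}[(i)]
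\item If $|u_{ij}(s_0)|<w$, then $\cL_{ij}(s,t)$ occurs with $s=t$.
\item If the segment $x_{ij}(s_0)+[h,3h]u_{ij}(s_0)$ comes within $5\eps$ of $x_{ij}(s')$, where $s'\le s_0$ and $s'\in[s,s+H)$, then $\cL_{ij}(s,t)$ occurs.
\end{enumerate}
In both cases $|u_{ij}|\le\delta^{-c}\sqrt\sigma$ on $[s,(t+2H)\wedge\tau]$.
\end{lemma}

\begin{proof}
In the first claim we omit factors $\delta^{-Cc}$. Under $\PP^*$, velocities have bounded density, so the condition on $U(s)$ has probability at most $\sigma^{3/2}$. This settles the case $s=t$. If $s<t$, the transition density is at most $\sigma^{-6}$. The variable $U(t)$ must lie in a set of volume $\sigma^{3/2}$. The variable $X(t)$ must then lie within $w^3$ of a parallelogram with sides at most $H\sqrt\sigma$, which is a set of volume $w^7\sigma$. The product of these four bounds is $w^7\sigma^{-2}$.

Claim (i) follows from \eqref{hold}. In case (ii), note that $3h|u_{ij}|+5\eps\le w^3$, and that during a time $H$ positions deviate from free motion by $\prec w^3$. This gives the condition on the distance. If $\sigma>\delta^c$, the bound on speeds follows from $|v_l|\prec1$. If $\sigma\le\delta^c$, the path is too short to wind around the torus. There is then $\sigma'\in[h,3h]$ with
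\[
\Big|\sigma'u_{ij}(s_0)+\int_{s'}^{s_0}u_{ij}\Big|\le5\eps .
\]
Since $u_{ij}$ varies by $\prec\sqrt\sigma$ and $\eps/h\le w$, we get $|u_{ij}|\prec\sqrt\sigma$.
\end{proof}

Fix $i$ and $s_0$, and work on $\{s_0\le\tau\}$. A pair irregular at $s_0$ is either revealed or forms a loop. The sum of $w^7\sigma^{-2}$ over the coarse times $s\le t$ is at most $Cw^7H^{-2}=Cw^3$. The sum of $\ell^{-3}\eps^2H\delta^{-c}$ over all coarse times is smaller. By Proposition~\ref{dom}, any $n$ given pairs $ij$ are all irregular with probability $\prec w^{3n}$. This bounds all factorial moments of the number of irregular pairs, which is therefore $\prec Nw^3$.

In the same way, $n$ given blurred velocities lie in a given ball of radius $\lambda\ge w$ with probability $\prec\lambda^{3n}$. The velocities at time $s_0$ are within $\prec w$ of the blurred velocities at the preceding coarse time. Using a polynomial family of balls, we find that every such ball contains $\prec N\lambda^3$ velocities. Hence (A1) holds at time $\tau$ w.o.p.

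\subsection{Proof of assumption (A2)}
A pair $e$ has an \emph{incident} at the grid time $s_0<\tau$ if it is irregular at $s_0$, if $\tau_e\le(s_0+2h)\wedge\tau$, and if $|q_e^{s_0}(t)|\le2$ for some $t\in[s_0+h,s_0+3h]$. By \eqref{crude}, w.o.p. every irregular force acting in $[h,\tau]$ comes from an incident.

\begin{lemma}\label{tree}
For every $p$ there is $K$ such that the following holds with probability $1-O(\delta^p)$. For each interval of length $3\Theta$, the graph of the pairs having an incident in this interval has no component with more than $K$ particles.
\end{lemma}

\begin{proof}
If a pair with an incident at $s_0$ is revealed at $s_0$, Lemma~\ref{loop}(ii) applies with $s'=\tau_e$. If it is unrevealed, one of the two cases of that lemma applies by Definition~\ref{defreg}, and $\tau_e\in[t,t+2H]$. So every incident produces a loop $\cL_e(s,t)$ together with a first contact in $[s,s+2H]$ or $[t,t+2H]$, at speed at most $\delta^{-c}\sqrt\sigma$.

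Fix a tree on $K+1$ particles, and such times for each of its edges. Under $\PP^*$ the bounds of Lemma~\ref{loop} multiply, as one sees by removing the leaves one at a time. We apply Proposition~\ref{dom} and sum over the times. There are $C\Theta/H$ possible values of $t$, so each edge contributes
\[
\prec\frac\Theta H\sum_{l\ge1}\frac{w^7}{(lH)^2}\;\ell^{-3}\eps^2H\sqrt{lH}\le C\ell^{-3}\eps^2w^4\Theta .
\]
Now $N\ell^{-3}\eps^2w^4\Theta=\ell^{-3}\delta^{0.02}\le\delta^{0.01}$. There are at most $C_KN^{K+1}$ trees and $C/h$ relevant intervals. The total probability is $\prec Nh^{-1}\delta^{0.01K}$, and we take $K$ large.
\end{proof}

Suppose $\tau>0$ and put $s_0=\tau-h$. If $|q_{ij}^\tau(t)|\le1$ with $t\in[\tau,\tau+2h]$, then $|q_{ij}^{s_0}(t)|\le2$ by \eqref{crude}. On $\Omega_{s_0}$, at most $D/2$ such pairs are unrevealed at $s_0$. The others have an incident at $s_0$, so there are at most $K$ of them. At time $0$, (A2) follows directly from Chernoff's bound. As $p$ is arbitrary, (A2) holds at time $\tau$ w.o.p.

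\subsection{Proof of assumption (A3)}
The bound on velocities is contained in \eqref{hold}. The bound on impulses follows from the next lemma.

\begin{lemma}\label{cluster}
With overwhelming probability, $|P_i(t)-P_i(t')|\le\delta^{0.485}$ for all $i$ and all $t,t'\le\tau$ with $|t-t'|\le\Theta$.
\end{lemma}

\begin{proof}
Fix $p$ and take $K\ge2$ from Lemma~\ref{tree}. The interval $[0,h]$ contributes at most $\delta^{1/2}$. Let $I$ be the intersection of $[h,\tau]$ with a given interval of length $2\Theta$ whose endpoints are grid times. Let $\Gamma$ be a component of the corresponding graph of incidents. Then $|\Gamma|\le K$, and during $I$ all irregular forces on $\Gamma$ are internal to $\Gamma$. We call $\Gamma$ \emph{quiet} at the times when no irregular force acts on any of its particles. Put $L=\delta^{0.99}$ and $c=10^{-3}/(12K)$.

We use two elementary facts. First, suppose that during a time at most $\delta^{0.98}$ a relative velocity stays within $|u|/2$ of a vector $u$ with $|u|\ge\delta^{0.495}$. Then the pair interacts only inside one interval of length $C\eps/|u|$, and $\int|F_{ij}|\le C\delta/|u|\le\delta^{1/2}$. We call such a pair \emph{transversal}.

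Second, for $G\subset\Gamma$ consider the internal energy
\[
E_G=\frac12\sum_{i\in G}|v_i-v_G|^2+\delta\sum_{i<j\text{ in }G}\phi(q_{ij}).
\]
While the velocities of $G$ have diameter at most $w/2$, all forces inside $G$ are irregular. They cancel in the derivative of $E_G$, so
\begin{equation}\label{energy}
\dot E_G=\sum_{i\in G}(v_i-v_G)\cdot\big(F_i^\reg+\text{irregular forces on $i$ from }\Gamma\setminus G\big).
\end{equation}
Lemma~\ref{incr}(ii) holds for all sets of at most $K$ particles at once, so we may apply it to random sets.

\step1 {\it For $L\le\sigma\le2\delta^{0.98}$, the velocities of $\Gamma$ vary by at most $\delta^{-c}\sqrt\sigma$ on any subinterval of $I$ of length at most $\sigma$.}

Let $c'=c/(K^2+1)$ and $V_l=\delta^{-lc'}\sqrt\sigma$. There is $l\in\{1,\dots,K^2\}$ such that, at the beginning of the subinterval, no relative speed in $\Gamma$ lies in $(V_l,V_{l+1}]$. The relation $|u_{ij}|\le V_l$ then divides $\Gamma$ into classes.

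Consider the motion until some velocity has changed by $(\sqrt K+4)V_l$. Up to that time, pairs from different classes are transversal. So for each class $G$ the mean $v_G$ varies by $\prec\sqrt\sigma$, which is $o(V_l)$. By \eqref{energy} and Lemma~\ref{incr}(ii), used with exponent $c'/2$, the energy $E_G$ increases by at most $o(V_l^2)$. The potential energy is $O(\delta)=o(V_l^2)$. Hence $|v_i-v_G|\le(\sqrt K+1)V_l$, and no velocity has changed by more than $(\sqrt K+3)V_l$. The threshold is thus never reached, which proves the claim.

\step2 {\it Every subinterval of $I$ of length $\delta^{0.98}$ contains a quiet interval of length $2L$.}

Let $\sigma_l=\delta^{0.98+12lc}$ for $1\le l\le K$. Starting from the trivial partition, we construct partitions of $\Gamma$ into $l$ classes such that velocities in different classes are at distance at least $\delta^{-2c}\sqrt{\sigma_l}$. Given such a partition, Step 1 shows that pairs from different classes are transversal during the next time $\sigma_l$.

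Suppose that some class $G$ has at least two elements, and put $V=\delta^{3c}\sqrt{\sigma_l}$. Assume that the velocities of $G$ keep a diameter at most $V$ during this time. Then $|E_G|\le C\delta^{6c}\sigma_l$ throughout. On the other hand, \eqref{energy} and Lemma~\ref{incr}(ii) show that $E_G$ increases by at least $\delta^c\sigma_l/2$, a contradiction. So the diameter exceeds $V$ at some time. At that time $G$ splits into two parts whose velocities are at distance at least $V/K\ge\delta^{-2c}\sqrt{\sigma_{l+1}}$. This is the next partition.

At some stage $l\le K$ all classes are singletons. Then all pairs are transversal for a time $\sigma_l\ge\delta^{0.981}$, and they interact only inside at most $K^2$ intervals of length $C\delta^{3/2}$. A quiet interval of length $2L$ remains. The total time used is less than $\delta^{0.98}$.

\step3 {\it A quiet period of length $L$ is unlikely to end.}

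In this step $\Gamma$ is any deterministic set of at most $K$ particles. For a grid time $s$, let $\mathcal R_s$ be the event that, for some $t\in[s+L,\tau]$, the set $\Gamma$ is quiet on $[s,t)$ and some pair $e=ij$ in $\Gamma$ has $|q_e(t)|\le1$. We claim that
\begin{equation}\label{return}
\PP_s(\mathcal R_s)\prec(\delta/L)^2=\delta^{0.02}.
\end{equation}
By \eqref{contact}, the pairs unrevealed at $s$ contribute $\lesssim\eps^2$. For the other pairs, $\theta_e$ is $\FF_s$-measurable. Let $t_1=s+\sigma$ be the last point of $s+\delta\mathbb N$ before $t$. As $\Gamma$ is quiet, $x_e(t_1)$ lies within $\prec\delta^{3/2}$ of the segment $\theta_e-[0,\delta]u_e(t_1)$. This remains true after blurring at scale $\omega=\delta^{1/2}$.

The event $\cP$ holds on $[s,t_1]$ with this value of $\omega$, so \eqref{dens} applies to $J=\{i,j\}$. For fixed $z_i$ and $v_j$, the position $x_j$ is confined to a tube of radius $\prec\delta^{3/2}$ inside a ball of radius $\prec\sigma^{3/2}$. The probability is therefore $\prec(\delta/\sigma)^3$. Summing over $\sigma\in\delta\mathbb N$ with $\sigma\ge L/2$ proves \eqref{return}.

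\step4 {\it Conclusion.}

Still for deterministic $\Gamma$, let $S_0$ be the left endpoint of $I$. Given $S_l$, let $s\ge S_l$ be the first multiple of $L$ such that $[s,s+L]$ is quiet. Let $t$ be the end of this quiet period, and $S_{l+1}$ the first grid time strictly after $t$. These $S_l$ are stopping times. We say that round $l$ \emph{fails} if $s\le S_l+\delta^{0.98}$, $t\le\tau$, and $|q_e(t)|\le1$ for some pair in $\Gamma$. This event is $\FF_{S_{l+1}}$-measurable.

There are at most $C\delta^{-0.01}$ candidates for $s$. By \eqref{return}, a round fails with conditional probability at most $\delta^{0.005}$, outside a negligible event. Choose $K'$ with $0.005K'\ge p+6K+2$. With probability $1-O(\delta^p)$, there are no $\Gamma$ and $I$ for which the first $K'$ rounds all fail.

Now let $\Gamma$ be the actual component. By Step 2, a round with $S_l+\delta^{0.98}\in I$ either fails or is quiet until the end of $I$. So the times in $I$ which are not quiet are covered by $K'$ intervals $[S_l-h,S_l+\delta^{0.98}]$. On each of them $P_i=v_i-v_i(0)-R_i$ varies by at most $C\delta^{0.49-c}$, by Step 1 and Lemma~\ref{incr}(i). Elsewhere $P_i$ is constant. As $p$ is arbitrary, the lemma follows.
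\end{proof}

\subsection{Proof of assumption (A4)}
On $\T^3\times\R^3$ let $\sB=(1-\eta^2\Delta_{x,v})^4$, and set
\[
\|g\|_*=\|\sB^{-1}g\|_{L^2},\qquad\|\psi\|_\eta=\max_{|\nu|\le8}\eta^{|\nu|}\|\partial^\nu\psi\|_\infty .
\]
We use four properties of these norms.
\begin{enumerate}[(N1)]
\item $\|\nabla^n\Psi\|_\infty\le C\eta^{-3-n}\|\sB\Psi\|_{L^2}$ for $n\le2$.
\item $\|\psi g\|_*\le C\|\psi\|_\eta\|g\|_*$.
\item If $\psi$ has bounded derivatives, $\|\sB^{-1}(\psi g)-\psi\sB^{-1}g\|_{L^2}\le C\eta\|g\|_*$.
\item If two measures satisfy $|g'|\le g$, then $\|g'\|_*+\eta\|\nabla g'\|_*\le C\|g\|_*$.
\end{enumerate}
The first is Sobolev's inequality and the second is Leibniz' rule, by duality. For the third, write $[\psi,\sB]=\sum_{|\nu|\le7}(\eta\partial)^\nu\circ\psi_\nu$ with $|\psi_\nu|\le C\eta$. For the fourth, the kernel of $(1-\Delta)^{-4}$ in $\R^6$ is a positive multiple of $|z|K_1(|z|)$, and the gradient of this function has modulus $|z|K_0(|z|)\le|z|K_1(|z|)$. Here $K_0,K_1$ are modified Bessel functions.

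Let $m=\langle v\rangle^4$ and $\tilde\mu=N^{-1}\sum_i\delta_{\tilde z_i}$. Our unknowns are
\[
r=\tilde\mu-f,\qquad\rho=\sB^{-1}(mr).
\]
From now on $\nabla=\nabla_v$ and $\|\cdot\|$ is the $L^2$ norm. Put $a_\eta=(1-\chi(\cdot/\eta))a$. Since $a(u)u=0$, we have $\nabla\cdot a_\eta=(1-\chi(\cdot/\eta))b$. Define
\[
\cA[g]=(k_\ell\otimes a_\eta)*_{x,v}g,\qquad Q'(g,g')=\nabla\cdot\big(\cA[g]\nabla g'-(\nabla\cdot\cA[g])g'\big).
\]

\begin{lemma}\label{flux}
The following holds w.o.p. For a grid time $s\le\tau$ and $t\le\tau$ with $|t-s|\le2h$,
\begin{equation}\label{coef}
|A_i(s)-\cA[\tilde\mu_t](\tilde z_i(t))|\lesssim\eta^2,\qquad|b_i(s)-\nabla\cdot\cA[\tilde\mu_t](\tilde z_i(t))|\lesssim\eta .
\end{equation}
Moreover $\partial_t\tilde\mu+v\cdot\nabla_x\tilde\mu=Q'(\tilde\mu,\tilde\mu)-\nabla\cdot\cE$ on $[2h,\tau]$, where
\[
\|m\cE\|_*\lesssim\eta(1+\|\rho\|)+\Xi,\qquad\int_{2h}^\tau\Xi^2\,dt\le\eta^2 .
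\]
\end{lemma}

\begin{proof}
\step1 We know that (A1) holds up to and including $\tau$. So replacing $a$ and $b$ by their truncations in $A_i$ and $b_i$ costs $\lesssim\eta^2$ and $\lesssim\eta$ respectively. Adding the irregular pairs then costs $\lesssim w^3\eta^{-2}$. Moving the points from $z_l(s)$ to $\tilde z_l(t)$ costs $\lesssim\delta^{0.37}\eta^{-3}$, by \eqref{hold}. This proves \eqref{coef}.

\step2 We have exactly $\partial_t\tilde\mu+v\cdot\nabla_x\tilde\mu=-\nabla\cdot\cJ$, with $\cJ=N^{-1}\sum_iF_i^\reg\delta_{\tilde z_i}$. Let $\chi^\flat=\chi(\delta^\beta v/2)$ and $m^\flat=m\chi^\flat$. By \eqref{hold}, $\chi^\flat=1$ near the support of $\tilde\mu$. For $s=t^-<\tau$ put
\[
\Xi(t)=\|m^\flat\cJ(t)-\E_s[m^\flat\cJ(t)]\|_* .
\]
Call a value of an unrevealed shift $\theta_e$ \emph{near} if $|q_e^s|\le1$ somewhere in $[s,s+2h]$. This has conditional probability $\pi_e\lesssim\eps^2h$. On $\Omega_s^e$, a value which is not near produces the cavity motion. By (N1) and \eqref{cav} with $\iota=Ch/\delta$, a near value changes $m^\flat\cJ(t)$ by $\lesssim(N\delta\eta^3)^{-1}$ in norm.

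Expose the unrevealed shifts one at a time. The resulting martingale differences have norm $\lesssim(N\delta\eta^3)^{-1}(\mathbf 1_{\theta_e\text{ near}}+\pi_e)$, up to terms whose moments are smaller than any power of $\delta$. Burkholder's inequality in Hilbert space \cite{Pin} gives, for every $p$,
\[
(\E_s\Xi(t)^p)^{1/p}\lesssim C_p\,(N\delta\eta^3)^{-1}(N^2\eps^2h)^{1/2}\le C_p\,\delta^{1.6}.
\]
Hence $\int\Xi^2\le\eta^2$ w.o.p.

\step3 Apply \eqref{mean} to $\Phi=(m^\flat\Psi)(\tilde z_i)$ with $\|\sB\Psi\|\le1$, and average over $i$. By (N1), $\E_s[m^\flat\cJ(t)]$ differs from
\[
\frac{m^\flat}N\sum_i\Big(2b_i(s)\delta_{\tilde z_i(s)}-\nabla\cdot\big(A_i(s)\delta_{\tilde z_i(s)}\big)\Big)
\]
by $\lesssim\delta^{0.45}\eta^{-4}+\delta^{1/2}\eta^{-5}\le\eta$. Moving the points to $\tilde z_i(t)$ has the same cost. By \eqref{coef}, (N2) and (N4), the result is within $\lesssim\eta\|\tilde\mu\|_*\le C\eta(1+\|\rho\|)$ of
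\[
m\big(2(\nabla\cdot\cA[\tilde\mu])\tilde\mu-\nabla\cdot(\cA[\tilde\mu]\tilde\mu)\big)=m\big((\nabla\cdot\cA[\tilde\mu])\tilde\mu-\cA[\tilde\mu]\nabla\tilde\mu\big).\qedhere
\]
\end{proof}

\begin{lemma}[Stability]\label{stab}
With overwhelming probability,
\[
\sup_{t\le\tau}\|\rho\|^2+\delta^{3\beta}\int_{2h\wedge\tau}^\tau\|\nabla\rho\|^2dt\le C\eps^{4\alpha}=C\delta^{400\beta}.
\]
\end{lemma}

\begin{proof}
By independence and (N1), $\|\rho(0)\|\prec N^{-1/2}\eta^{-3}$. Up to time $2h\wedge\tau$, $\rho$ changes by $\lesssim\delta^{1/2}\eta^{-4}$. Afterwards
\[
\partial_tr+v\cdot\nabla_xr=Q'(f,r)+Q'(r,f)+Q'(r,r)+\big(Q'(f,f)-Q(f,f)\big)-\nabla\cdot\cE .
\]
We multiply by $m$, apply $\sB^{-1}$ and take the scalar product with $\rho$. This is legitimate, since $\sB^{-1}\delta_z$ belongs to $H^4$ and decays exponentially.

\step1 {\it Transport and sources.} The operator $\sB^{-1}[\sB,v\cdot\nabla_x]$ is a Fourier multiplier bounded uniformly in $\eta$. So transport contributes at most $C\|\rho\|^2$.

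Since $k$ is even, $\cA[f]-A_f$ and its derivatives are $O(\ell^2+\eta^2)$, and they are $O(\eta^2)$ if $f$ does not depend on $x$. In both cases of the theorem they are $O(\eps^{2\alpha})$. So $Q'(f,f)-Q(f,f)$ contributes at most $C\eps^{2\alpha}\|\rho\|$. The term $\nabla\cdot\cE$ contributes at most $C\|m\cE\|_*(\|\rho\|+\|\nabla\rho\|)$.

\step2 {\it Diffusion.} Let $\bar A=\cA[f]+(1-\chi^\flat)I$. This matrix has bounded derivatives, and $\bar A\ge\lambda_*I$ with $\lambda_*=C^{-1}\delta^{3\beta}$ by \eqref{ell}. As $(1-\chi^\flat)\nabla\tilde\mu=0$, we can write
\[
mQ'(f,r)=\nabla\cdot(\bar A\nabla(mr))+\psi_1\cdot\nabla(mr)+\psi_0\,mr+m\nabla\cdot((1-\chi^\flat)\nabla f),
\]
where $\psi_0$ and $\psi_1$ are bounded with their derivatives, uniformly in $\delta$. The last term is $O(\delta^p)$ in $L^2$ for all $p$. We use (N2) and (N3), and integrate $\rho\,\psi_1\cdot\nabla\rho$ by parts. The contribution of $Q'(f,r)$ is then at most
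\[
-(\lambda_*-C\eta)\|\nabla\rho\|^2+C\|\rho\|^2+C\eps^{4\alpha}.
\]

\step3 {\it Variation of the coefficients.} Write $g=m^{-1}\sB g_1$ and move $\sB$ onto the kernel of $\cA[g]$. Since $\eta\le\ell$ and $|(\eta\partial)^\nu a_\eta(u)|\le C_\nu/|u|$, we get for $|\nu|\le8$
\[
|(\eta\partial)^\nu\cA[g](x,v)|\le\iint\frac{\bar k(x-y)\,|g_1(y,v_*)|}{|v-v_*|\,\langle v_*\rangle^4}\,dy\,dv_*,
\]
with $\|\bar k\|_{L^1}\le C$ and $\|\bar k\|_{L^2}\le C\ell^{-3/2}$. The Cauchy--Schwarz inequality gives
\begin{equation}\label{Abound}
\|\cA[g]\|_{L^2_xL^\infty_v}+\ell^{3/2}\|\cA[g]\|_\eta\le C\|mg\|_* .
\end{equation}
Since $\nabla\cdot b=0$ away from the origin, $\nabla^2:a_\eta=\eta^{-3}\psi(\cdot/\eta)$ for a fixed $\psi\in C_c^\infty$. So $\|\nabla^2:\cA[r]\|\le C\|\rho\|$ by Young's inequality. Therefore
\[
Q'(r,f)=\cA[r]:\nabla^2f-(\nabla^2:\cA[r])f
\]
contributes at most $C\|\rho\|^2$.

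Next, $\|m\nabla r\|_*\le C(\|\rho\|+\|\nabla\rho\|)$. We apply \eqref{Abound} to $r$ and to $\nabla r$, and use (N2). This shows that $Q'(r,r)$ contributes at most $C\ell^{-3/2}\|\rho\|(\|\rho\|+\|\nabla\rho\|)^2$.

\step4 As long as $\ell^{-3/2}\|\rho\|\le\delta^{4\beta}$, the previous steps give
\[
\frac d{dt}\|\rho\|^2+\lambda_*\|\nabla\rho\|^2\le C\|\rho\|^2+C\eps^{4\alpha}+C\lambda_*^{-1}\|m\cE\|_*^2 .
\]
By Lemma~\ref{flux}, the time integral of the last term is $\lesssim\eta^2$, hence at most $\eps^{4\alpha}$. Gronwall's lemma gives the stated bound. In particular $\ell^{-3/2}\|\rho\|\le C\delta^{50\beta}$, so by continuity the restriction holds up to $\tau$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{close}]
Only (A4) and the bound in $W_1$ remain. By \eqref{coef}, \eqref{Abound} and Lemma~\ref{stab},
\[
|A_i(\tau)-A_f(\tau,z_i(\tau))|\le C\eps^{2\alpha}+C\ell^{-3/2}\|\rho(\tau)\|\le C\delta^{50\beta}.
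\]
For $b_i$ we apply \eqref{coef} with every $t\in[s,s+h]$ and integrate. This gives
\[
h\sum_{2h\le s<\tau}|b_i(s)-b_f(s,z_i(s))|^2\le C\eps^{4\alpha}+C\ell^{-3}\int_{2h\wedge\tau}^\tau(\|\rho\|^2+\|\nabla\rho\|^2)\le C\delta^{97\beta}.
\]
The terms $s=0,h,\tau$ are $\lesssim h$ by (A1). So (A4) holds at time $\tau$.

Let $\psi$ be $1$-Lipschitz with $\psi(0)=0$. Then $\bar\psi=\psi/m$ has bounded $L^2$ norm and Lipschitz constant, and
\[
\langle r,\psi\rangle=\langle\rho,\bar\psi\rangle+\langle mr,\bar\psi-\sB^{-1}\bar\psi\rangle .
\]
The first term is $O(\eps^{2\alpha})$. The second is $\lesssim\eta$, because $\|\bar\psi-\sB^{-1}\bar\psi\|_\infty\le C\eta$ and $mr$ has total variation $\lesssim1$. Finally $W_1(\mu_t,\tilde\mu_t)\le\delta^{0.37}$ by \eqref{hold}.
\end{proof}

\section{Chaos of trajectories}\label{s5}

\begin{proof}[Proof of Theorem~\ref{main}(2)]
We now know that $\tau=T$ w.o.p. By \eqref{hold} it suffices to study $\tilde z=(\tilde z_1,\dots,\tilde z_n)$. By Lemma~\ref{incr}(i) and Kolmogorov's criterion, the linear interpolations of the $R_i$ with mesh $\delta$ are tight. They differ from the $R_i$ by $\prec\delta^{1/2}$, so $\tilde z$ is tight.

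Let $\Psi\in C_c^\infty((\T^3\times\R^3)^n)$. We have
\[
\frac d{dt}\Psi(\tilde z)=\sum_i\big(\tilde v_i\cdot\nabla_{x_i}\Psi+F_i^\reg\cdot\nabla_{v_i}\Psi\big)(\tilde z).
\]
We apply \eqref{mean} with $\Phi=\nabla_{v_i}\Psi(\tilde z)$, and then (A4). For $t_1<t_2$ this shows that
\[
\E_{t_1}\Big[\Psi(\tilde z(t_2))-\Psi(\tilde z(t_1))-\int_{t_1}^{t_2}\sum_i\big(v_i\cdot\nabla_{x_i}+2b_f\cdot\nabla_{v_i}+A_f:\nabla_{v_i}^2\big)\Psi(\tilde z(t))\,dt\Big]
\]
tends to zero in $L^1$, the coefficients being evaluated at $(t,\tilde z_i(t))$. So every limit point solves the martingale problem for $n$ independent copies of \eqref{sde}.

The matrix $A_f$ is nonnegative with bounded second derivatives, so its square root is Lipschitz and this martingale problem has a unique solution \cite[Chapter 5]{SV}. By exchangeability the law of $z_1(t)$ is $\E\mu_t$, which converges to $f_t$ by part (1).
\end{proof}

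\end{document}
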